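# Integrable homogeneous polynomial potentials in the plane: the complete list for all degrees k ≥ 5

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find all meromorphically integrable natural Hamiltonian systems with two degrees of freedom whose potential is a complex homogeneous polynomial of degree $k\ge5$. No genericity is assumed, and the degree of the first integral in the momenta is not restricted. The potential is separable in Cartesian, parabolic or polar coordinates, or is divisible by $(q_1\pm iq_2)^{k-1}$, or is equivalent to $(q_1+iq_2)^5(q_1-iq_2)^2$. Apart from this last, already known, exception, this proves a conjecture of Maciejewski and Przybylska. The main step shows that one Darboux point with Hessian eigenvalue $\lambda\le1$ determines the form of an integrable potential.

Keywords: integrability; homogeneous potentials; Darboux points; higher order variational equations.

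## 1. Introduction

A particle moving in a plane under a homogeneous polynomial potential is one of the simplest mechanical systems which can be chaotic. When is it integrable? For degrees $k\ge5$ few examples are known: the potentials separable in Cartesian, parabolic or polar coordinates, one complex family [7], and a single potential of degree seven [14]. One may wonder if this list is short only because nobody has looked far enough.

A direct search for first integrals [7, 15] cannot decide this, since it needs a bound on their degree in the momenta. The theories of Ziglin [19] and of Morales and Ramis [12] need no such bound. They restrict the Hessian eigenvalue $\lambda$ at each Darboux point to an infinite table. Maciejewski and Przybylska found a relation among the eigenvalues at different Darboux points. They deduced that, for a given $k$, a generic integrable potential has only finitely many possible spectra [10, 11]. This led to the classification for $k=3$ [9] and, up to one family, for $k=4$ [10].

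Their method treats one degree at a time, and their relation has unexpected solutions for $k=14,17,19,\dots$. The survey [11] ends with the conjecture that, for $k>4$, a potential with an additional polynomial first integral has one of degree at most two in the momenta. It is left open there even for generic potentials.

Later, Bostan, Combot and Safey El Din [3] computed necessary conditions up to degree nine, and were left with undecided candidates already for $k=5$. Combot showed that higher order variational equations can determine an integrable potential from its behaviour at one Darboux point. He did so for small eigenvalues in degree $-1$ [5], and for $\lambda=1$ in all degrees $k\ne0,\pm2$ [4]. Combot, Maciejewski and Przybylska [6] classified the integrable monomials in $q_1\pm iq_2$.

In this paper we prove that the known list is complete for every $k\ge5$. We do not solve the relation among the eigenvalues. In the main case we use only its sign, which provides a Darboux point with $\lambda\le1$. At that point we compare the potential, order by order, with an integrable model. The idea of such a comparison is Combot's. What is new is its realisation for all $k\ge5$ and all admissible $\lambda<1$. The central case is $\lambda=(k-1)/(2k)$, where the obstruction comes from periods of the Fermat curve. We also settle the potentials for which the relation among the eigenvalues is not available.

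The paper is arranged as follows. Section 2 contains the definitions, the main theorem and the known results which we use. Section 3 derives integrability conditions from the holonomy of a straight line solution. Section 4 applies them to Darboux points with $\lambda\le1$. Section 5 contains the global analysis and the applications, and Section 6 lists open problems.

## 2. Integrability

We consider the Hamiltonian
$$H=\tfrac12(p_1^2+p_2^2)+V(q_1,q_2)$$
on $\mathbb C^4$, where $V\neq0$ is a homogeneous polynomial of degree $k\ge3$.

**Definition 2.1.** The potential $V$ is *integrable* iff $H$ has a first integral which is meromorphic in a connected neighbourhood of the origin and functionally independent of $H$.

This covers first integrals which are polynomial, rational, or meromorphic on $\mathbb C^4$. Potentials $V(\boldsymbol q)$ and $V(A\boldsymbol q)$ are *equivalent* if $AA^T$ is a non-zero scalar matrix. In particular, $V$ is equivalent to its non-zero multiples. Equivalence preserves integrability.

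Put $z=q_1+iq_2$, $w=q_1-iq_2$, so that $\dot z=p_1+ip_2$, $\dot w=p_1-ip_2$. Define polynomials $P_k$ by
$$\sum_{k\ge0}P_ks^k=\Big(1-q_1s-\tfrac14q_2^2s^2\Big)^{-1},\qquad P_k=q_1^k+\tfrac{k-1}{4}q_1^{k-2}q_2^2+\cdots .$$

**Theorem 2.2.** *A homogeneous polynomial potential of degree $k\ge5$ is integrable if and only if it is equivalent to one of the following, where $a,b,c\in\mathbb C$.*

| item | $V$ | additional first integral |
|---|---|---|
| 1 | $q_1^k+cq_2^k$ | $p_1^2+2q_1^k$ |
| 2 | $\frac12P_k$ | $J=p_2(q_2p_1-q_1p_2)+\frac14q_2^2P_{k-1}$ |
| 3 | $(q_1^2+q_2^2)^{k/2}$, $k$ even | $L=q_1p_2-q_2p_1$ |
| 4 | $z^{k-1}(az+bw)$ | $\dot z^2+\frac{4b}{k}z^k$ |
| 5 | $z^5w^2$, $k=7$ | $\dot z^3(w\dot z-z\dot w)+z^6\big(w^2\dot z^2-2zw\dot z\dot w+\frac14z^2\dot w^2\big)-z^{12}w^3$ |

These first integrals are known [7, 14] and can be checked by differentiation. Our task is to prove that there are no other integrable potentials.

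Let $\mathscr D(V)$ be the set of *proper non-isotropic Darboux points*. These are the directions $[\boldsymbol d]\in\mathbb{CP}^1$ having a representative with $V'(\boldsymbol d)=\boldsymbol d$ and $d_1^2+d_2^2\ne0$. We denote by $\lambda(\boldsymbol d)$ the eigenvalue of $V''(\boldsymbol d)$ on the line orthogonal to $\boldsymbol d$. We rely on two published theorems.

**Theorem 2.3 (Morales–Ramis [12]).** *Let $k\ge5$, let $H$ have an additional rational first integral, and let $[\boldsymbol d]\in\mathscr D(V)$. Then, for some $p\in\mathbb Z$, the number $\lambda(\boldsymbol d)$ equals*
$$p+\tfrac k2p(p-1)\qquad\text{or}\qquad \tfrac{k-1}{2k}+\tfrac k2p(p+1),$$
*or else $k=5$ and it equals $-\frac9{40}+\frac5{18}(1+3p)^2$ or $-\frac9{40}+\frac1{10}(2+5p)^2$.*

The admissible values $\lambda\le1$ are therefore
$$0,\quad 1,\quad \frac{k-1}{2k},\qquad\text{and, for }k=5,\quad \frac{19}{360},\ \frac7{40},\ \frac{27}{40},\ \frac{319}{360}.\tag{2.1}$$

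**Theorem 2.4 (Combot–Maciejewski–Przybylska [6]; see also [1, Theorem 1]).** *Let $V=z^aw^b$ with integers $a\ge b\ge0$. Then $H$ has an additional rational first integral iff $b\le1$, or $a=b$, or $(a,b)=(5,2)$.*

We also need Ziglin's lemma [19] with weights. Give integer weights to linear canonical coordinates, so that both conjugate pairs have the same total weight. For a function or a differential form $F$, let $F^\circ$ be its part of lowest weight and let $\nu(F)$ be that weight. For a quotient, these are computed from the numerator and the denominator.

**Lemma 2.5 (Ziglin).** *Let $H$ be a natural Hamiltonian with a polynomial potential vanishing at the origin, and let $F$ be a first integral independent of $H$. Assume that $F$ is rational, or that all weights are positive and $F$ is meromorphic at the origin. Then, for some polynomial $Z$, the function $Z(H,F)^\circ$ is a rational first integral of $H^\circ$ independent of $H^\circ$.*

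*Proof.* Lowest parts of commuting functions commute, so only independence is at issue. The integer $\Delta(F)=\nu(dH\wedge dF)-\nu(H)-\nu(F)$ is non-negative, and it vanishes iff $H^\circ$ and $F^\circ$ are independent.

If it is positive, take an irreducible weighted homogeneous polynomial $Z(X,Y)$ with $Z(H^\circ,F^\circ)=0$. Then $Z_Y(H^\circ,F^\circ)\ne0$. Hence $\nu(Z_Y(H,F))=\deg Z-\nu(F)$, while $\nu(Z(H,F))>\deg Z$. Since $dH\wedge dZ(H,F)=Z_Y\,dH\wedge dF$, we get $\Delta(Z(H,F))<\Delta(F)$. We repeat this step until $\Delta=0$. ∎

With weight $2$ for $q_i$ and weight $k$ for $p_i$ we have $H^\circ=H$. So an integrable potential always has an additional *rational* first integral.

## 3. General theory

Let $[\boldsymbol d]\in\mathscr D(V)$ have eigenvalue $\lambda$, and write $(x,y,p,\eta)$ for $(q_1,q_2,p_1,p_2)$. After a rotation and a multiplication by a constant,
$$U:=2V=x^k+\mu x^{k-2}y^2+\sum_{j\ge3}b_jx^{k-j}y^j,\qquad \mu=\frac{k\lambda}2 .\tag{3.1}$$
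The level $H=\frac12$ contains, in the plane $y=\eta=0$, the phase curve
$$\Gamma=\{(x,\psi)\mid \psi^2=1-x^k,\ x\psi\ne0\},\qquad dt=dx/\psi .$$
Near $\Gamma$ we take $x$ as the independent variable on this level. The orbits satisfy $dy/dx=K_\eta$ and $d\eta/dx=-K_y$, where
$$K=-p=-\psi\sqrt{1-(\eta^2+U-x^k)/\psi^2}.\tag{3.2}$$
The linear part of this system is the normal variational equation
$$\dot y=\eta,\qquad\dot\eta=-\mu x^{k-2}y.\tag{3.3}$$

Fix $o\in\Gamma$ and call the $(y,\eta)$-plane over $o$ *the fibre*. Continuation of solutions along a loop $\gamma$ based at $o$ gives an area preserving germ $\Phi_\gamma$ of the fibre. Its linear part $T_\gamma$ is the monodromy of (3.3). We call $\gamma$ *neutral* iff $T_\gamma$ is the identity.

For neutral $\gamma$ we have $\Phi_\gamma=\exp X$ for a unique formal vector field $X$ vanishing to second order. The Taylor coefficients of $\exp(sX)$ are polynomials in $s$. So whatever is preserved by all iterates of $\Phi_\gamma$, be it the area form or a meromorphic germ, is preserved by $X$. In particular, $X$ is Hamiltonian, with a formal Hamiltonian $h_\gamma(y,\eta)$ of order at least three.

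The next lemma is the elementary form of the theorems of Ziglin [19] and of Morales, Ramis and Simó [13] which we need. By a leading term we mean the term of lowest degree in $(y,\eta)$.

**Lemma 3.1.** *If $V$ is integrable, there is a non-constant homogeneous rational function $f^\circ$ on the fibre such that:*

1. *$f^\circ\circ T_\gamma=f^\circ$ for every loop $\gamma$;*
2. *for neutral $\gamma$, the leading term of $h_\gamma$ commutes with $f^\circ$;*
3. *$\{h_\gamma,h_\sigma\}=0$ for all neutral $\gamma,\sigma$.*

*Proof.* Let $F$ be an additional rational first integral. The levels of $H$ are irreducible, and on all but finitely many of them $F$ is defined and non-constant. By scaling we may assume that $H=\frac12$ is such a level.

In flow box coordinates $F$ does not depend on $x$. So it defines a non-constant meromorphic germ $f$ on the fibre, and $f\circ\Phi_\gamma=f$. After subtracting a constant if necessary, its leading term $f^\circ$ is non-constant. This gives 1.

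For neutral $\gamma$ we have $\{h_\gamma,f\}=0$, which gives 2. Finally, $dh_\gamma$ and $dh_\sigma$ are both proportional to $df\ne0$, which gives 3. ∎

**Lemma 3.2.** *Let $K^0$ be another Hamiltonian holomorphic near $\Gamma\times\{0\}$. Assume that $K-K^0=R_j+O(j+1)$, where $R_j$ is homogeneous of degree $j\ge3$ in $(y,\eta)$. Then, for neutral $\gamma$,*
$$h_\gamma=h^0_\gamma+M_\gamma+O(j+1),\qquad M_\gamma=\oint_\gamma R_j\,dx .$$
*Here $R_j$ is evaluated on the solution of (3.3) starting at the given point of the fibre.*

*Proof.* Write the flow of $K$ as $\Phi^0\circ\Psi$, where $\Phi^0$ is the flow of $K^0$. Then $\Psi$ is the flow of $(K-K^0)\circ\Phi^0$. At the end of $\gamma$ it equals the identity plus the Hamiltonian vector field of $M_\gamma$, up to terms of degree $\geq j$. Thus $\Phi_\gamma$ and $\Phi_\gamma^0$ agree below degree $j-1$, and in degree $j-1$ they differ by this field. The same holds for their logarithms. ∎

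If two potentials of the form (3.1) have the same $\mu$ and first differ by $\delta=b_j-b_j^0\ne0$, then (3.2) gives
$$M_\gamma=\frac\delta2\oint_\gamma x^{k-j}y^j\,dt.\tag{3.4}$$

To study these integrals we use the Fermat curve $u^k+v^k=2$. The formulae
$$x=uv,\qquad\psi=\tfrac12(u^k-v^k)$$
make its part $\widetilde\Gamma=\{x\psi\ne0\}$ an unramified covering of $\Gamma$. On it
$$\dot u=-\tfrac12v^{k-1},\qquad\dot v=\tfrac12u^{k-1},\qquad dt=u\,dv-v\,du.\tag{3.5}$$
Put $\omega_{a,b}=u^{a-1}v^{b-1}dt$. We call holomorphic forms on a curve *independent* iff no non-trivial linear combination of them has all its periods equal to zero. The following fact is classical.

**Lemma 3.3.** *Forms $\omega_{a,b}$, with $a,b$ positive and not divisible by $k$, and with pairs $(a,b)$ distinct modulo $k$, are independent on $\widetilde\Gamma$.*

*Proof.* A combination without periods has a primitive holomorphic on the whole affine Fermat curve. For $k$-th roots of unity $\zeta_1,\zeta_2$, the map $(u,v)\mapsto(\zeta_1u,\zeta_2v)$ multiplies $\omega_{a,b}$ by $\zeta_1^a\zeta_2^b$. These characters are distinct. Averaging shows that each $\omega_{a,b}$ occurring in the combination equals $dg$, where $g(\zeta_1u,\zeta_2v)=\zeta_1^a\zeta_2^b\,g(u,v)$.

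Such a $g$ vanishes at $(2^{1/k},0)$ and at $(0,2^{1/k})$. But $\omega_{a,b}$ is positive on the arc $u,v>0$ joining these points, a contradiction. ∎

Since $\omega_{a,a}=x^{a-1}dt$, the lemma also gives independence of such forms on $\Gamma$.

## 4. Integrability of homogeneous potentials. Local analysis

**Theorem 4.1.** *Let $V$ be integrable of degree $k\ge5$, and let $\lambda(\boldsymbol d)\le1$ for some $[\boldsymbol d]\in\mathscr D(V)$. Then, in the normalisation (3.1), $U$ is $x^k+b_ky^k$, or $P_k$, or $(x^2+y^2)^{k/2}$ with $k$ even.*

By (2.1), this follows from the three propositions of this section.

### 4.1. Eigenvalues 0 and 1

The case $\lambda=1$ below, and the use of a commutator of loops, are due to Combot [4]. We include this case because one argument covers both eigenvalues.

**Proposition 4.2.** *Let $V$ be integrable. If $\lambda=0$, then $U=x^k+b_ky^k$. If $\lambda=1$, then $k$ is even and $U=(x^2+y^2)^{k/2}$.*

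*Proof.* Take the model $U^0=x^k$ for $\lambda=0$, and $U^0=x^k(1+y^2/x^2)^{k/2}$ for $\lambda=1$. It has the first integral $I=\eta$, respectively $I=x\eta-yp$. On the fibre $dI\ne0$, so there are local canonical coordinates $(\varphi,I)$. Each $\Phi^0_\gamma$ preserves $I$ and the area, so it has the form $(\varphi,I)\mapsto(\varphi+g_\gamma(I),I)$. Hence the maps $\Phi_\gamma^0$ commute.

The solutions of (3.3) are
$$y=x^\lambda(\alpha+\beta\vartheta),\qquad \vartheta=\int_o x^{-2\lambda}dt,$$
and $(\alpha,\beta)$ are linear canonical coordinates on the fibre. Suppose that $U$ and $U^0$ first differ in degree $j$, by $\delta\ne0$. Put $\omega=x^{k-j+\lambda j}dt$. We claim that $d\vartheta$ and $\omega$ are not independent.

Assume that they are. Choose loops $\gamma_1,\gamma_2$ whose periods $\Theta_i=\oint_{\gamma_i}d\vartheta$ and $\Omega_i=\oint_{\gamma_i}\omega$ satisfy $\Theta_1\Omega_2\ne\Theta_2\Omega_1$. We have $T_{\gamma_i}(\alpha,\beta)=(\alpha+\Theta_i\beta,\beta)$, and some $\Theta_i$ is non-zero. By Lemma 3.1, $f^\circ$ does not depend on $\alpha$.

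The loop $\gamma=\gamma_1\gamma_2\gamma_1^{-1}\gamma_2^{-1}$ is neutral, and $h_\gamma^0=0$. By (3.4),
$$h_\gamma=\frac\delta2\oint_\gamma(\alpha+\beta\vartheta)^j\omega+O(j+1).$$
With $I_i=\int_{\gamma_i}\vartheta\omega$, the four pieces of $\gamma$ give
$$\oint_\gamma\vartheta\omega=I_1+(I_2+\Theta_1\Omega_2)-(I_1+\Theta_2\Omega_1)-I_2=\Theta_1\Omega_2-\Theta_2\Omega_1\ne0 .$$
So the leading term of $h_\gamma$ contains $\alpha^{j-1}\beta$ and does not commute with $f^\circ(\beta)$. This contradicts Lemma 3.1 and proves the claim.

For $\lambda=0$ the two forms are $\omega_{1,1}$ and $\omega_{k+1-j,\,k+1-j}$. By Lemma 3.3 they are independent for $3\le j\le k-1$. Hence either $U=U^0$ or $j=k$.

For $\lambda=1$ we have $\omega=\omega_{k+1,k+1}$ and
$$d\vartheta=x^{-2}dt=-d(\psi/x)-\big(\tfrac k2-1\big)\,\omega_{k-1,k-1}.$$
These are independent for every $j$. Hence $U=U^0$, which is a polynomial only for even $k$. ∎

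### 4.2. Eigenvalue (k−1)/(2k)

Here all solutions of (3.3) are algebraic, and we use part 3 of Lemma 3.1.

**Proposition 4.3.** *If $V$ is integrable, $k\ge5$ and $\lambda=(k-1)/(2k)$, then $U=P_k$.*

*Proof.* We have $\mu=(k-1)/4$, as for the model $U^0=P_k$. By (3.5), $u$ and $v$ solve (3.3) and have Wronskian one. Hence $y=\alpha u+\beta v$, where
$$\alpha=y\dot v-\eta v,\qquad\beta=\eta u-y\dot u$$
are canonical coordinates on the fibre. In this proof all loops lie on $\widetilde\Gamma$, so all are neutral.

The leading term on the fibre of the first integral $J$ of the model is
$$\eta(y\psi-x\eta)+\tfrac14x^{k-1}y^2=\alpha\beta .$$
So Lemma 3.1 holds for the model with $f^\circ=\alpha\beta$. Since
$$\{\alpha^r\beta^s,\alpha\beta\}=(r-s)\alpha^r\beta^s,\tag{4.1}$$
the leading term of every non-zero $h^0_\gamma$ is a multiple of a power of $\alpha\beta$. Let $m$ be the least order of the series $h_\gamma^0$, with $m=\infty$ if they all vanish.

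Suppose that $U$ and $P_k$ first differ in degree $j$, where $3\le j\le k$, by $\delta\ne0$. Formula (3.4) reads
$$M_\gamma=\frac\delta2\sum_{r+s=j}\binom jr\alpha^r\beta^s\oint_\gamma\omega_{k+1-s,\,k+1-r}.$$
Let $\widehat M_\gamma$ be this sum without the term $r=s$. We claim that the polynomials $\widehat M_\gamma$ span a space of dimension at most one.

Let first $m\ge j$. Then $h_\gamma$ has no terms of degree below $j$. Its term of degree $j$ is $\widehat M_\gamma$, plus a multiple of $(\alpha\beta)^{j/2}$ if $j$ is even. By Lemma 3.1 these terms commute pairwise. Two commuting binary forms of the same degree are linearly dependent, and the claim follows.

Let now $m<j$. Write $h^0_\gamma=c_\gamma(\alpha\beta)^{m/2}+O(m+1)$, and fix a loop $\sigma$ with $c_\sigma\ne0$. Both $\{h_\gamma,h_\sigma\}$ and $\{h^0_\gamma,h^0_\sigma\}$ vanish. By Lemma 3.2, the term of degree $m+j-2$ of their difference gives
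$$\{c_\sigma M_\gamma-c_\gamma M_\sigma,\ (\alpha\beta)^{m/2}\}=0 .$$
By (4.1), $c_\sigma\widehat M_\gamma=c_\gamma\widehat M_\sigma$. This proves the claim.

Consequently, no two of the forms $\omega_{k+1-s,\,k+1-r}$ with $r+s=j$ and $r\ne s$ are independent. However, Lemma 3.3 supplies two independent ones.

- For $3\le j\le k-1$, the pairs $(r,s)=(j,0)$ and $(0,j)$ give $\omega_{k+1,\,k+1-j}$ and $\omega_{k+1-j,\,k+1}$.
- For $j=k$, the pairs $(r,s)=(k,0)$ and $(k-2,2)$ give $\omega_{k+1,1}$ and $\omega_{k-1,3}$. Here $k\ge5$ ensures that $k-2\ne2$ and $k\nmid3$.

This contradiction shows that $U=P_k$. ∎

### 4.3. Icosahedral eigenvalues

**Proposition 4.4.** *If $k=5$ and $\lambda\in\{\frac{19}{360},\frac7{40},\frac{27}{40},\frac{319}{360}\}$, then $V$ is not integrable.*

*Proof.* Assume that $V$ is integrable.

*Step 1: no $h_\gamma$ has terms of degree three or four.* Yoshida's variable $x^5$ [18] turns (3.3) into a hypergeometric equation. Its exponent differences are $\frac15$, $\frac12$ and
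$$\tau=\tfrac1{10}\sqrt{9+40\lambda}\in\{\tfrac13,\tfrac25,\tfrac35,\tfrac23\}.$$
By Schwarz's list [16], its projective monodromy group is the icosahedral group $A_5$. The covering $x^5:\Gamma\to\mathbb C\setminus\{0,1\}$ is Abelian and $A_5$ is perfect. So the matrices $T_\gamma\in\mathrm{SL}(2,\mathbb C)$ form a finite group with projective image $A_5$.

Let $g$ be the leading term of some $h_\gamma\neq0$. For any loop $\sigma$, the series $h_\gamma\circ\Phi_\sigma$ is the Hamiltonian of a conjugate neutral loop. By Lemma 3.1, $g\circ T_\sigma$ commutes with $g$, and so is proportional to it. The zeros of $g$ in $\mathbb{CP}^1$ therefore form an $A_5$-invariant set. Every orbit has at least twelve points, so $\deg g\ge12$.

*Step 2: a bound for primitives.* Let $\mathscr R=\mathbb C[x,\psi,y,\eta]/(\psi^2+x^5-1)$. We write its elements with degree at most one in $\psi$. The time derivative along (3.3) is
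$$D=\psi\partial_x-\tfrac52x^4\partial_\psi+\eta\partial_y-\mu x^3y\,\partial_\eta .$$
Give $x,y$ weight $2$ and $\psi,\eta$ weight $5$. Then $\mathscr R$ is graded modulo $10$, and $D$ has weight $3$.

Let $R\in\mathscr R$ be homogeneous of degree $j\in\{3,4\}$ in $(y,\eta)$. Assume that its weights are divisible by $10$ and at most $N_0$, and that $\oint_\gamma R\,dt=0$ for all neutral loops and all solutions of (3.3). We claim that $R=DG$, where $G\in\mathscr R$ has degree $j$ in $(y,\eta)$ and has weights congruent to $7$ modulo $10$ and at most $N_0-3$.

Indeed, the solutions of (3.3) are algebraic, and they are single-valued on a finite Galois covering of $\Gamma$. On this covering $R\,dt$ has no periods, so its primitive is algebraic. Express the initial data of the solution through $(y,\eta)$ and average over the covering group. This gives $G$ with $DG=R$ and with coefficients rational in $x,\psi$.

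At each point of the affine curve $\psi^2=1-x^5$, the time $t$ is a local coordinate and (3.3) is regular. So the coefficients have no poles there, and $G\in\mathscr R$. We keep only its component of weight $7$ modulo $10$.

Let $G_N$ be the part of $G$ of highest weight $N$, and suppose that $N>N_0-3$. Then $DG_N=0$ on the curve $\psi^2=-x^5$. Parametrise this curve by $x=-\xi^2$, $\psi=\xi^5$, so that $\xi$ has weight one and $D\xi=-\xi^4/2$. The linear forms
$$\ell_\pm=\xi^{\rho_\pm}\big(\eta+\tfrac12\rho_\pm\xi^3y\big),\qquad\rho_\pm=-\tfrac32\pm5\tau,$$
satisfy $D\ell_\pm=0$, because $\rho_\pm(\rho_\pm+3)=4\mu$. They are linearly independent and have weights $\frac72\pm5\tau$. Hence $G_N$ is a polynomial in $\ell_\pm$ with constant coefficients, and
$$N=\tfrac72j+5\tau(2r-j)\quad\text{for some integer } r.$$
Now $30\tau$ is an even integer. For $j=3$ this makes $6N$ odd, and for $j=4$ it makes $3N$ even. Both are impossible, since $N$ is an odd integer. The claim is proved.

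*Step 3: degree three.* Apply Lemma 3.2, with $K^0$ the Taylor polynomial of $K$ of degree two, so that $h_\gamma^0=0$. By Step 1, $R=b_3x^2y^3$ satisfies the assumptions of Step 2 with $N_0=10$. No monomial of degree three in $(y,\eta)$ has weight $7$. Hence $G=0$ and $b_3=0$.

*Step 4: degree four.* Put $S=\mu x^3y^2$ and $Q=\eta^2+S$. By (3.2), the term of degree four of $K\,dx$ is
$$\Big(\tfrac12b_4xy^4+\frac{Q^2}{8\psi^2}\Big)dt .$$
Since $b_3=0$, Lemma 3.2 and Step 1 show that its integrals over neutral loops vanish. From $DQ=3\psi S/x$, $D(x/\psi)=\frac52\psi^{-2}-\frac32$ and $D(y\eta^3)=\eta^4-3\eta^2S$ we get
$$\frac{Q^2}{\psi^2}=D\Big(\frac{2xQ^2}{5\psi}+\frac35y\eta^3\Big)+\frac35\big(\eta^2S-3S^2\big).$$
So Step 2 applies, with $N_0=20$, to
$$R=\tfrac{20}3b_4xy^4+\mu x^3y^2\eta^2-3\mu^2x^6y^4 .$$
In degree four there are no monomials of weight $7$ and three of weight $17$. Thus $G=Ax^2\psi y^4+Bx^3y^3\eta+Cy\eta^3$, and
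$$DG=2Axy^4-\big(\tfrac92A+\mu B\big)x^6y^4+(4A+3B)x^2\psi y^3\eta+3(B-\mu C)x^3y^2\eta^2+C\eta^4 .$$
The equation $DG=R$ gives in turn $C=0$, $B=\mu/3$, $A=-\mu/4$, and finally $-\frac98\mu=\frac83\mu^2$. This is impossible, because $\mu>0$. ∎

## 5. Integrability of homogeneous potentials. Global analysis

Write
$$V=\sum_{l=l_-}^{l_+}c_lz^lw^{k-l},\qquad c_{l_\pm}\ne0,\qquad m_\pm=2l_\pm-k .$$
The reflection $q_2\mapsto-q_2$ replaces $(m_-,m_+)$ by $(-m_+,-m_-)$.

### 5.1. Relation among eigenvalues

The following relation is due to Maciejewski and Przybylska [10]. In this form it appears in [3], see also [17]. We recall the short proof.

**Lemma 5.1.** *Assume that $m_-m_+\ne0$ and that $\lambda(\boldsymbol d)\ne1$ for all $[\boldsymbol d]\in\mathscr D(V)$. Then $\mathscr D(V)$ has at most $(m_+-m_-)/2$ elements, and*
$$\sum_{[\boldsymbol d]\in\mathscr D(V)}\frac1{\lambda(\boldsymbol d)-1}=\frac k2\Big(\frac1{m_-}-\frac1{m_+}\Big).\tag{5.1}$$

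*Proof.* Let $g(\theta)=V(\cos\theta,\sin\theta)=\sum c_le^{i(2l-k)\theta}$. Non-isotropic directions are parametrised by $\xi=e^{2i\theta}\in\mathbb C^\star$. The points of $\mathscr D(V)$ are those where $g'=0\ne g$, and there $\lambda-1=g''/(kg)$. The bound follows because $e^{-im_-\theta}g'$ is a polynomial of degree $(m_+-m_-)/2$ in $\xi$.

The form $k(g/g')\,d\theta$ is rational in $\xi$ and regular at the zeros of $g$. Its residues are $1/(\lambda-1)$ at the points of $\mathscr D(V)$, $-k/(2m_-)$ at $\xi=0$, and $k/(2m_+)$ at $\xi=\infty$. Their sum is zero. ∎

### 5.2. Obstruction for perturbations of the radial potential

If $m_-=0$, relation (5.1) is not available. In this case we use Poincaré's perturbation argument, with a complex rotation providing the small parameter.

**Proposition 5.2.** *If $k=2n\ge4$ and $0=m_-<m_+$, then $V$ is not integrable.*

*Proof.* Take the canonical coordinates $(z,w,p_z,p_w)$, where $p_z=\dot w/2$ and $p_w=\dot z/2$. Give them the weights $(1,-1,-1,1)$. A rotation by $\varphi$ multiplies a function of weight $\nu$ by $e^{i\nu\varphi}$. After multiplying $V$ by a constant,
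$$H=H_0+W+\cdots,\qquad H_0=2p_zp_w+\tfrac12(zw)^n,\qquad W=cz^{n+s}w^{n-s},$$
where $c\ne0$, $s\ge1$, and the omitted terms have weights greater than $2s$.

Suppose that $V$ is integrable. By Lemma 2.5 there is a rational first integral $F=F_\nu+F_{\nu+1}+\cdots$ whose lowest part $F_\nu$ is a first integral of $H_0$ independent of $H_0$.

We first show that $\nu=0$. The rotation number of the real Liouville tori of $H_0$ is analytic in the energy and in $L\neq0$. By Bertrand's theorem [2, §8] it is not a rational constant. So the tori with dense orbits fill a dense subset of $\mathbb R^4$. Take one on which neither the numerator nor the denominator of $F_\nu$ vanishes identically. Then $F_\nu$ is a non-zero constant on it. The torus is invariant under rotations, hence $\nu=0$.

Thus $H_0$, $L$ and $F_0$ commute pairwise. It follows that $dF_0=A\,dH_0+B\,dL$, where $A$ and $B\ne0$ are rational first integrals of $H_0$. The part of weight $2s$ of $\{F,H\}=0$ is $\{F_{2s},H_0\}+\{F_0,W\}=0$. Since $\{W,L\}=2isW$, the rational function
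$$G=\frac{F_{2s}-AW}{2isB}$$
satisfies $\dot G=W$ along the flow of $H_0$.

Take a complex orbit of $H_0$, with energy $E$ and $L\ne0$, which is not contained in the polar set of $G$. In polar coordinates,
$$\dot r^2=2E-r^{2n}-L^2r^{-2},\qquad \dot\theta=Lr^{-2}.$$
On a branch at $r=\infty$ we have convergent Laurent expansions
$$\dot r=\pm ir^n\big(1+O(r^{-2n})\big),\qquad\theta=\theta_0\pm\frac{iL}{n+1}r^{-n-1}+O(r^{-3n-1}).$$
So $G$ is a meromorphic function of $r$ at infinity, and $dG$ has no residue there. On the other hand,
$$dG=c\,r^{2n}e^{2is\theta}\frac{dr}{\dot r}=\mp ic\,e^{2is\theta_0}\Big(r^n\mp\frac{2sL}{n+1}\,\frac1r+O(r^{-n})\Big)dr .$$
As $n\ge2$, the residue is non-zero, a contradiction. ∎

### 5.3. Proof of Theorem 2.2

Let $V$ be integrable. By Theorem 2.3 all $\lambda(\boldsymbol d)$ are real. If one of them is at most $1$, Theorem 4.1 gives item 1, 2 or 3. So assume that $\lambda(\boldsymbol d)>1$ for all $[\boldsymbol d]\in\mathscr D(V)$. This set may be empty.

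If $m_-<0<m_+$, the right-hand side of (5.1) is negative and the left-hand side is not. So, after a reflection if necessary, $m_-\ge0$. If $m_-=0$, then $m_+=0$ by Proposition 5.2, which is item 3.

There remains the case $m_->0$. Put $a=l_-$ and $b=k-a<a$. Give $(z,w,p_z,p_w)$ the weights $(2,0,a-1,a+1)$. Then
$$H^\circ=2p_zp_w+c_az^aw^b .$$
By Lemma 2.5 and Theorem 2.4, either $b\le1$ or $(a,b)=(5,2)$. If $b\le1$, then $z^{k-1}$ divides $V$, which is item 4.

Let $(a,b)=(5,2)$. Then $k=7$, $m_-=3$ and $m_+\in\{3,5,7\}$. For $k=7$ the least admissible eigenvalue greater than $1$ is $6$, so each term of the sum in (5.1) is at most $\frac15$.

- For $m_+=5$ there is at most one term, but the sum must equal $\frac7{15}$.
- For $m_+=7$ there are at most two terms, but the sum must equal $\frac23$.

Both cases are impossible. Hence $m_+=3$ and $V=c_5z^5w^2$, which is item 5. ∎

### 5.4. Applications

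The first consequence is read from the table in Theorem 2.2. It proves Conjecture 7.1 of [11] for all potentials but one, and it does so for meromorphic first integrals rather than only polynomial ones.

**Corollary 5.3.** *An integrable homogeneous polynomial potential of degree $k\ge5$ which is not equivalent to $z^5w^2$ has an additional polynomial first integral of degree at most two in the momenta.*

In [11] a potential is called generic iff all its Darboux points are proper and simple. The next statement contains the restricted version of the conjecture posed there. In the plane, it replaces the finiteness of the set of spectra by an explicit list valid in all degrees.

**Corollary 5.4.** *Let $V$ be integrable of degree $k\ge5$. If $V$ is generic, it is equivalent to $q_1^k+cq_2^k$ or to $P_k$. If $V$ is real, a real rotation and a real factor bring it to item 1, 2 or 3.*

*Proof.* Items 3, 4 and 5 are divisible by $z^2$, so they have an improper Darboux point. If $V$ is real, a maximum of $|V|$ on the unit circle is a real point of $\mathscr D(V)$ with $\lambda\le1$, and Theorem 4.1 applies. ∎

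**Corollary 5.5.** *If a polynomial potential of degree $k\ge5$, not necessarily homogeneous, has an additional rational first integral, then its part of degree $k$ is equivalent to a potential listed in Theorem 2.2.*

*Proof.* Drop the constant term and apply Lemma 2.5 with weight $-2$ for $q_i$ and $-k$ for $p_i$. ∎

Finally, we decide the quartic family left open in [10, 11]. For analytic first integrals this was done by Llibre, Mahdi and Valls [8].

**Corollary 5.6.** *The potential $V=\frac\alpha2q_1^2(q_1+iq_2)^2+\frac14(q_1^2+q_2^2)^2$ is integrable iff $\alpha\in\{0,-2\}$.*

*Proof.* We have $8V=(\alpha+2)z^2w^2+2\alpha z^3w+\alpha z^4$. For $\alpha\notin\{0,-2\}$, Proposition 5.2 applies. The two remaining potentials have the form of items 3 and 4, whose first integrals are valid also for $k=4$. ∎

## 6. Open problems and perspectives

The bound $k\ge5$ in Theorem 2.2 is sharp, since for $k=3$ and $k=4$ there are further integrable potentials with quartic first integrals [9, 10]. Together with those two papers and Corollary 5.6, the theorem completes the classification of integrable homogeneous polynomial potentials with two degrees of freedom.

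Our results do not cover three or more degrees of freedom. For real potentials the starting point survives, because at a maximum of $|V|$ on the unit sphere all non-trivial eigenvalues are at most one. What is missing is a version of Theorem 4.1 with several normal directions, possibly having different eigenvalues. For complex potentials one would also have to find such a Darboux point from the relations of [11].

For the Newton equations considered in [11] we have no Hamiltonian $K$, so Section 3 does not apply as it stands. The examples given there show that the list of integrable forces is much longer.
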